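\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\def\ep{\epsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\la{\langle}
\def\ra{\rangle}
\def\les{\lessapprox}
\def\ges{\gtrapprox}
\def\cA{\mathcal A}
\def\cQ{\mathcal Q}
\def\cT{\mathcal T}
\def\cW{\mathcal W}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Op}{Op}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The two-fluid Euler--Maxwell system in 2D]{Global regularity of the two-fluid Euler--Maxwell system in 2D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-fluid Euler--Maxwell system, in which compressible electron and ion fluids move in the electromagnetic field that they generate. We prove that in two space dimensions small, smooth, localized, irrotational perturbations of the neutral equilibrium exist for all time and scatter. This was known in three dimensions, and in two dimensions for one-fluid reductions of the system.
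\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Derivation of the equation}
A fully ionized plasma consists of a light fluid of electrons and a heavy fluid of ions. The electron Euler--Poisson model, whose small two-dimensional solutions were studied in \cite{IoPa1,LiWu,Zh}, comes from two approximations: the ions are frozen, and the magnetic field is dropped. Here we make neither. Our assumptions are these.
\begin{itemize}
\item The species $\sigma\in\{e,i\}$ are \emph{nonrelativistic}, with masses $m_\sigma$ and charges $q_e=-1$, $q_i=1$.
\item They are \emph{warm and adiabatic}, with the pressure law of \cite{GIP,Zh}. The density is $1+n_\sigma$ and the pressure is $\Theta_\sigma(1+n_\sigma)^2/2$, where $\Theta_\sigma>0$.
\item The motion is \emph{two-dimensional}. The unknowns depend on $x\in\R^2$, the velocities $v_\sigma$ and the fields $E,B$ take values in $\R^3$, and $\nabla=(\partial_1,\partial_2,0)$.
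\end{itemize}
With $c$ the speed of light, we obtain the \textbf{two-fluid Euler--Maxwell system}
\begin{equation}\label{EM}
\begin{aligned}
\partial_tn_\sigma+\nabla\cdot((1+n_\sigma)v_\sigma)&=0,\\
m_\sigma(\partial_tv_\sigma+v_\sigma\cdot\nabla v_\sigma)+\Theta_\sigma\nabla n_\sigma&=q_\sigma(E+v_\sigma\times B),\\
\partial_tB+\nabla\times E=0,\qquad \partial_tE-c^2\nabla\times B&=-\textstyle\sum_\sigma q_\sigma(1+n_\sigma)v_\sigma.
\end{aligned}
\end{equation}

\subsection{Conservation laws}
The flow preserves \textbf{Gauss's law} and the condition of \textbf{irrotationality},
\begin{equation}\label{constr}
\nabla\cdot E=n_i-n_e,\qquad q_\sigma B+m_\sigma\nabla\times v_\sigma=0\quad(\sigma=e,i),
\end{equation}
both of which we impose. Then $v_\sigma=\nabla\psi_\sigma-q_\sigma A/m_\sigma$, where $B=\nabla\times A$ and $\nabla\cdot A=0$. The momentum equation becomes
\[
m_\sigma(\partial_tv_\sigma+\nabla|v_\sigma|^2/2)+\Theta_\sigma\nabla n_\sigma=q_\sigma E.
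\]
The conserved \textbf{energy} is $H_2+H_3$, where
\[
H_2=\frac12\int|E|^2+c^2|B|^2+\sum_\sigma(m_\sigma|v_\sigma|^2+\Theta_\sigma n_\sigma^2),\qquad H_3=\frac12\sum_\sigma\int m_\sigma n_\sigma|v_\sigma|^2.
\]

\subsection{Normalization}
The thermal speeds $c_\sigma$ and the ion-acoustic speed $c_s$ are given by $c_\sigma^2=\Theta_\sigma/m_\sigma$ and $c_s^2=(\Theta_e+\Theta_i)/(m_e+m_i)$. We assume
\begin{equation}\label{par}
10c_s\le c_e\le c/2.
\end{equation}
For hydrogen the first inequality holds whenever $\Theta_i\le17\Theta_e$. The second holds in a nonrelativistic plasma. After rescaling $x$ and $t$ we have $c_e=1$ and $m_e^{-1}+m_i^{-1}=1$. Put $\mathbf w=(q_\sigma m_\sigma^{-1/2})_{\sigma=e,i}$, a unit vector, so that $c_s^2=\mathbf w_i^2+\mathbf w_e^2c_i^2$. Let
\[
\mathbf M(r)=r^2\operatorname{diag}(1,c_i^2)+\mathbf w\mathbf w^T=\mathbf O\operatorname{diag}(\Lambda_e^2,\Lambda_i^2)\mathbf O^T,\qquad \Lambda_b(r)=\sqrt{1+c^2r^2}.
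\]
Here $\Lambda_e>\Lambda_i\ge0$, and $\mathbf O(r)$ is a rotation, smooth in $r^2$, with $\mathbf O-I$ a symbol of order $-2$. We identify functions of $r=|\xi|$ with Fourier multipliers. The \emph{branches} $e,i,b$ are the Langmuir, ion-acoustic and light waves.

Let $\mathbf x_\sigma=m_\sigma^{1/2}|\nabla|^{-1}n_\sigma$, $\mathbf y_\sigma=m_\sigma^{1/2}|\nabla|\psi_\sigma$ and $\mathcal PF=(|\nabla|^{-1}(\partial_1F_2-\partial_2F_1),F_3)$. With $\Lambda$ acting diagonally, define
\[
(U_e,U_i)=\Lambda^{1/2}\mathbf O^T\mathbf x+i\Lambda^{-1/2}\mathbf O^T\mathbf y,\qquad U_b=\Lambda_b^{1/2}\mathcal PA-i\Lambda_b^{-1/2}\mathcal PE.
\]
Then \eqref{EM}--\eqref{constr} is equivalent to
\begin{equation}\label{Ut}
\partial_tU+i\Lambda U=\cQ(U,U),
\end{equation}
where the symmetric real-bilinear map $\cQ$ is given on the diagonal by
\begin{equation}\label{Q}
\begin{aligned}
(\cQ_e,\cQ_i)&=-\Lambda^{1/2}\mathbf O^T\big(m_\sigma^{1/2}|\nabla|^{-1}\nabla\cdot(n_\sigma v_\sigma)\big)_\sigma-\tfrac i2\Lambda^{-1/2}\mathbf O^T\big(m_\sigma^{1/2}|\nabla||v_\sigma|^2\big)_\sigma,\\
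\cQ_b&=i\Lambda_b^{-1/2}\mathcal P\textstyle\sum_\sigma q_\sigma n_\sigma v_\sigma.
\end{aligned}
\end{equation}
These variables are canonical: $i\cQ(U,U)$ is the gradient of $H_3$ for the inner product $\Re\la\cdot,\cdot\ra_{L^2}$.

\subsection{The main theorem}
Equation \eqref{Ut} commutes with $\partial_1$, $\partial_2$ and $\Omega=x_1\partial_2-x_2\partial_1$. We write $\Gamma^k$ for any product of $k$ of these fields, and put
\[
\|g\|_{H^N_\Gamma}=\sum_{k\le N}\|\Gamma^kg\|_{L^2}\approx\|(1-\Delta-\Omega^2)^{N/2}g\|_{L^2}.
\]

\begin{theorem}\label{main}
Assume \eqref{par}. There are $N$ and $\ep_0>0$ such that if the initial data satisfy \eqref{constr} and
\begin{equation}\label{data}
\sum_{k\le N+1}\|\la x\ra\Gamma^k(n,v,E,B)(0)\|_{L^2(\R^2)}\le\ep\le\ep_0,
\end{equation}
then \eqref{EM} has a unique global solution in $C(\R,H^{N+1})$. It satisfies
\[
\|U(t)\|_{H^N_\Gamma}+\la t\ra^{1/5}\|(n,v,E,B)(t)\|_{L^\infty}\lesssim\ep,
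\]
and $e^{it\Lambda}U(t)$ converges in $H^{N-1}_\Gamma$ as $t\to\pm\infty$.
\end{theorem}

\begin{remark}
(i) Both polarizations of light are included. The planar system, in which $v_{\sigma,3}=E_3=B_1=B_2=0$, is a special case.

(ii) Condition \eqref{par} contains the range $m_e/m_i\le10^{-3}$, $1\le\Theta_e/\Theta_i\le100$, $c^2\ge6c_e^2$ of the three-dimensional theorem in \cite{GIP}.

(iii) We have not optimized $N$ or the rate of decay. The proof uses rotations, and makes no claim about the torus.
\end{remark}

\subsection{Previous work on global regularity}
In 3D, global irrotational solutions were constructed for the electron Euler--Poisson system by Guo \cite{Guo}, for the ion system by Guo--Pausader \cite{GuPa}, and for the electron Euler--Maxwell system by Germain--Masmoudi \cite{GeMa} and Ionescu--Pausader \cite{IoPa2}. Guo--Ionescu--Pausader \cite{GIP} then treated the full system \eqref{EM}.

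In 2D, the global results in the literature known to us concern a single fluid. The electron Euler--Poisson system is due to Ionescu--Pausader \cite{IoPa1} and Li--Wu \cite{LiWu}. Zheng \cite{Zh} lowered the spatial weight that they require and obtained lifespans on large tori. Deng--Ionescu--Pausader \cite{DIP} treated the electron Euler--Maxwell system. For recent work on the ion Euler--Poisson system, including the 2D case, see \cite{EJW} and its references. The closest results to Theorem \ref{main} are \cite{GIP} and \cite{DIP}.

\subsection{Main ideas of the proof}
The argument of \cite{DIP} propagates decay close to $t^{-1}$. With moving ions even linear waves decay only like $t^{-5/6}$, because $\Lambda_i$ has an inflection point. The system also has large sets of three-wave resonances (Raman and Brillouin scattering, two-plasmon decay, Langmuir decay). Some of them degenerate at zero frequency, where $\Lambda_i(0)=0$ and $\Lambda_e(0)=\Lambda_b(0)$.

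From \cite{Zh} we take the plan of combining normal forms \cite{Sh} in the energy estimate with an $L^2_tL^\infty_x$ bound and a small fractional weight. Three further ingredients handle the resonances.
\begin{itemize}
\item \textbf{Trilinear estimates.} If one of three waves has angular regularity, their interaction is bounded, with arbitrarily small loss, by unweighted norms of Bourgain type \cite{Bo}. If that wave is also localized, there is a gain. The use of rotations, and the curvature argument behind the gain, adapt ideas of \cite{DIP}. See \cite{Ta,GLNW} for angular regularity in Strichartz estimates.
\item \textbf{Energy estimates.} The Hamiltonian structure removes the worst high-frequency terms (compare the strongly semilinear structure in \cite{DIP}). The resonant quasilinear terms that remain are not collinear, so they contain a null form \cite{Kl}. This gains $\la x\ra^{-1}$, and a rough local smoothing estimate suffices.
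\item \textbf{A ranked $Z$-norm.} A space-time resonance reproduces exactly the weight of its inputs. We give slightly different weights to four families of waves, so that at each such resonance the output has less than the average weight of the inputs. This plays the role of the separation condition of \cite{GeMa}.
\end{itemize}

\subsection{Organization}
Section \ref{S2} reduces the theorem to a bootstrap proposition. Section \ref{S3} describes the resonances and proves the linear estimates. Sections \ref{S4}, \ref{S5} and \ref{S6} contain the trilinear, energy and $Z$-norm estimates.

\section{Local wellposedness and the bootstrap proposition}\label{S2}

\subsection{Notation}
Fix a smooth radial $\varphi$, equal to 1 for $|x|\le1$ and to 0 for $|x|\ge2$. The parameters $\lambda,\ell,L,T,H$ are dyadic. Let $P_{\le\lambda}=\varphi(D/\lambda)$, $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ and $P_{>\lambda}=1-P_{\le\lambda}$. The spatial cutoffs $Q_{\le\ell},Q_\ell$ are defined in the same way, with $Q_1=Q_{\le1}$. We write $g^+=g$ and $g^-=\bar g$. Choose
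\[
\alpha=2/9,\qquad1\gg\beta\gg\theta\gg\gamma\gg\delta>0,\qquad N_0=\lceil\delta^{-2}\rceil,\qquad N=6N_0^2.
\]
At times $t\approx T$ we put $K=T^\delta$. The notation $A\les B$ means $A\lesssim K^CB$, with $C$ independent of the small constants. It absorbs dyadic sums of $O(\log T)$ terms. An error is \emph{negligible} if it carries a factor $T^{-5}$. Frequencies below $T^{-10}$ are negligible by Bernstein's inequality and will be ignored.

A symbol is \emph{admissible} for the branch $\sigma$ if it is a combination of $1$ and $\xi_j/|\xi|$ with radial coefficients, and $|\nabla^ka|\lesssim_k\Lambda_\sigma^{1/2}|\xi|^{-k}$. The fields $n,v,E,B$ are sums of admissible multipliers applied to $U^\pm$. By \eqref{Q}, $\cQ_\sigma$ is a finite sum of terms
\begin{equation}\label{term}
a_0(D)\big[a_1(D)U_{\sigma_1}^\pm\cdot a_2(D)U_{\sigma_2}^\pm\big],
\end{equation}
with $a_0,a_1,a_2$ admissible for $\sigma,\sigma_1,\sigma_2$.

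Let $\Pi=P_{\le K}\varphi(i\Omega/K)$. A function is \emph{tame} if its frequencies and its angular Fourier modes are $O(K)$. An \emph{$\ell$-atom} is a time-independent function $P_{\le K}g'$, where $g'$ has angular modes $O(K)$, is supported in $|x|\le2\ell$, and satisfies $\|g'\|_{L^2}\lesssim1$.

For $L^2_x$-valued functions, with $\tilde g$ the Fourier transform in time, let
\[
\|g\|_X^2=T^{-1}\int\la T\tau\ra^{1+2\delta}\|\tilde g(\tau)\|_{L^2}^2d\tau,\qquad\|F\|_Y^2=T\int\la T\tau\ra^{-1+2\delta}\|\tilde F(\tau)\|_{L^2}^2d\tau.
\]
We use $X$ as a restriction norm on $[T/8,8T]$, so that $\|g\|_X\approx\|g\|_{L^2}$ for constant $g$. Mixed norms $L^pL^q$ are taken over this interval or the subinterval in use. The following are standard properties of Sobolev spaces on the line.
\begin{itemize}
\item[(X1)] $\int\|\tilde g\|_{L^2}d\tau\lesssim\|g\|_X$. The part of $g$ with \emph{modulation} $|\tau|\ge\mu$ has $L^2L^2$ norm $\lesssim\mu^{-1/2}\|g\|_X$.
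\item[(X2)] For an interval $J\subset[T/8,8T]$, $\|1_JF\|_Y+\|\int_0^t1_JF\|_X\lesssim\|F\|_Y$ and $|\int_J\la F,g\ra dt|\lesssim\|F\|_Y\|g\|_X$.
\item[(X3)] $\|F\|_Y\les\sup_{\|g\|_X\le1}|\int\la F,g\ra dt|+T^{-5}\|F\|_{L^2L^2}$, by splitting at $|\tau|=T^{12}$.
\end{itemize}

\subsection{Local wellposedness}
The system \eqref{EM} is symmetrizable hyperbolic, hence locally wellposed \cite{Ka}. Commuting with $\la x\ra\Gamma^k$ gives a linear Gronwall inequality for the norm in \eqref{data} as long as $\|U\|_{H^N_\Gamma}$ is small. Under that condition the solution continues, and is continuous in this norm.

The map $(n,v,E,B)\mapsto U$ has order at most $1/2$. At low frequency it consists of Calder\'on--Zygmund operators and, for $U_i$, a factor $|\nabla|^{-1/2}$. (For $U_e$, use $\mathbf w\cdot\mathbf x=|\nabla|^{-1}\nabla\cdot E$.) By the Stein--Weiss inequality $U$ is continuous in $H^N_\Gamma$, and
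\begin{equation}\label{U0}
\|U(0)\|_{H^N_\Gamma}+\|\la x\ra^{1/4}U(0)\|_{L^2}\lesssim\ep.
\end{equation}
The components $U_e,U_i$ have a derivative to spare, which justifies the energy identities below.

\subsection{The bootstrap proposition}
Split light waves into a slow part $g_{b_-}=\varphi(2\nabla\Lambda_b(D))g_b$ and a fast part $g_{b_+}=g_b-g_{b_-}$. Their group speeds are $\le1$ and $\ge1/2$ respectively. For the four \emph{families} $\rho$ define
\begin{gather*}
\rk(i)=0,\quad\rk(b_+)=1,\quad\rk(e)=2,\quad\rk(b_-)=5,\qquad\alpha_\rho=\alpha+\gamma\rk(\rho),\\
\|g\|_{Z_T}=\sum_\rho\|(T+|x|)^{\alpha_\rho}g_\rho\|_{L^2}.
\end{gather*}
For a solution on $[0,T^*]$ let $V=e^{it\Lambda}U$ be the profile. Put $I_1=[0,2]\cap[0,T^*]$, and $I_T=[T/2,2T]\cap[0,T^*]$ for $T\ge2$. When $2T\le T^*$ define
\[
V_{\le T}=V(0)+\int_0^\infty\varphi(s/T)\partial_sV\,ds,\qquad V_1=V_{\le1},\qquad V_T=V_{\le T}-V_{\le T/2}\quad(T\ge2).
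\]
Thus $V_{\le T}$ is an average of $V$ over $[T,2T]$. Let $K_1=T^\gamma$. Let $\mathcal J$ act as $\la D/K_1\ra^{-N_0}$ on the branches $e,i$, and as the identity on $b$.

\begin{proposition}\label{boot}
Assume \eqref{U0} and $\ep\le\ep_1\ll1$. Suppose that for all dyadic $T\ge1$,
\begin{align}
\sup_{[0,T^*]}\|U\|_{H^N_\Gamma}&\le\ep_1,\label{B1}\\
\sum_{k\le N}\|1_{I_T}\mathcal J\Gamma^k\partial_tV\|_Y&\le\ep_1T^{-\delta},\label{B2}\\
\|1_{I_T}(T+|x|)^{\alpha-\theta}\partial_tV\|_Y&\le\ep_1,\label{B3}\\
\|V_T\|_{Z_T}&\le\ep_1T^{-\delta}\qquad\text{if }2T<T^*.\label{B4}
\end{align}
Then these bounds hold with $C(\ep+\ep_1^{3/2})$ in place of $\ep_1$, the last one whenever $2T\le T^*$. Moreover $\|(n,v,E,B)(t)\|_{L^\infty}\lesssim\ep_1\la t\ra^{-1/5}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\ep_1$ be a large multiple of $\ep$. The left sides of \eqref{B1}--\eqref{B3} are continuous in $T^*$; for \eqref{B3} see \eqref{crude} below. So the set of $T^*$ for which the hypotheses hold is nonempty and closed. It is open by the proposition and the local theory. By \eqref{B3} and (X2), $V(t)$ converges in $L^2$, hence in $H^{N-1}_\Gamma$. Negative times follow by reversing the signs of $t,v,B$.
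\end{proof}

From now on $T$ is large, unless stated otherwise.

\section{Resonances and linear dispersive estimates}\label{S3}

\subsection{The dispersion relations}
Write $\Lambda_i(r)=rp(r)$.

\begin{lemma}\label{disp}
(i) We have $\max(1,r^2+0.99)\le\Lambda_e^2\le1+r^2$ and $0.99r\la r\ra^{-1}\le\Lambda_e'\le\min(1,r)$. Also $\nabla^2\Lambda_e\ge0.98\la\xi\ra^{-3}$ and $\Lambda_e''\le1.1$.

(ii) We have $1\lesssim\Lambda_i'\le p\le c_s$, $-p'\approx r\la r\ra^{-4}$, $|p'|\le c_s$ and $|\Lambda_i''|\le4c_s$. Also $|\Lambda_i''|+|\Lambda_i'''|\gtrsim\la r\ra^{-C}$.

(iii) Let $\sigma,\sigma'\in\{e,b\}$ and $\Phi=\Lambda_\sigma(\xi)-\Lambda_{\sigma'}(\xi-\eta)\pm\Lambda_i(\eta)$. If $|\nabla\Lambda_{\sigma'}(\xi-\eta)|\le1/6$, then
\begin{equation}\label{Breg}
\Phi-\eta\cdot\nabla_\eta\Phi\ge(\Lambda_\sigma-\Lambda_{\sigma'})(\xi)+\tfrac1{40}\min(|\eta|,|\eta|^2).
\end{equation}
\end{lemma}

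\begin{proof}
$\Lambda_e^2$ is the maximum of $z\cdot\mathbf Mz=a_zr^2+b_z$ over unit vectors $z$, where $a_z,b_z\le1$. Comparison with $z=(1,0)$ and $z=\mathbf w$ gives the bounds on $\Lambda_e^2$. It also shows that $a_z,b_z\ge\mathbf w_e^2\ge0.99$ at the maximizer. The function $(a_z|\xi|^2+b_z)^{1/2}$ touches $\Lambda_e$ from below. This proves (i), except for the last bound.

Let $y=r^2$, $f(y)=\Lambda_i^2$ and $d=\Lambda_e^2-\Lambda_i^2$. Solving the characteristic equation gives
\[
f''=-2(1-c_i^2)^2\mathbf w_e^2\mathbf w_i^2d^{-3},\qquad\Lambda_e^2p^2=c_s^2+c_i^2y.
\]
Hence $c_i^2\le f'\le p^2\le c_s^2$ and $p\ge c_s\la r\ra^{-1}$. It follows that $0.99\la r\ra^2\le d\le\la r\ra^2$ and $|f''|\le2.1c_s^2\la r\ra^{-6}$. Now use
\begin{gather*}
\Lambda_i'=\frac{f'}p,\qquad pp'=r\int_0^1tf''(ty)\,dt,\qquad\int_0^1\frac{t\,dt}{(1+ty)^3}=\frac1{2(1+y)^2},\\
\Lambda_i''=\frac{2rf''}p-\frac{f'p'}{p^2},\qquad\Lambda_e\Lambda_e''+(\Lambda_e')^2=1+c_i^2-f'-2yf''.
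\end{gather*}
These give the rest of (i), and all of (ii) but its last bound.

For that bound, let $l(r)$ be a tangent line to the odd function $rp(r)$. Then
\[
\det(\mathbf M-l^2)=(\Lambda_e^2-l^2)(rp-l)(rp+l)
\]
is a nonzero polynomial of degree at most 4. The last factor has a real zero, because $l'>0$. So $rp-l$ vanishes to order at most 3. Thus $|\Lambda_i''|+|\Lambda_i'''|$ is positive on $[0,\infty)$, and being semialgebraic it has a polynomial lower bound.

For (iii) put $\zeta=\xi-\eta$. The left side of \eqref{Breg} equals
\[
(\Lambda_\sigma-\Lambda_{\sigma'})(\xi)+\big[\Lambda_{\sigma'}(\zeta+\eta)-\Lambda_{\sigma'}(\zeta)-\eta\cdot\nabla\Lambda_{\sigma'}(\zeta)\big]\mp|\eta|^2p'(|\eta|).
\]
By (ii) the last term is at most $\frac1{10}\min(|\eta|,|\eta|^2)$ in size. If $\sigma'=e$ then $|\zeta|\le1/5$, so for $|\eta|\le1$ the bracket is at least $0.49\la1.2\ra^{-3}|\eta|^2\ge|\eta|^2/8$. By convexity it is at least $|\eta|/8$ for $|\eta|\ge1$. For $\sigma'=b$ argue in the same way with $c\zeta$ and $c\eta$.
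\end{proof}

\subsection{Three-wave resonances}
Consider three waves with branches $\sigma_j$, signs $\iota_j=\pm$ and frequencies $\xi_1+\xi_2+\xi_3=0$. Assume $r_j=|\xi_j|\lesssim K$, and write $\Lambda_j=\Lambda_{\sigma_j}$. Let $s_j=-r_j$ for the longest side of this triangle and $s_j=r_j$ for the other two. Put
\[
\Phi=\sum_j\iota_j\Lambda_j(r_j),\qquad h=s_1+s_2+s_3,\qquad w_j=\partial\Phi/\partial s_j.
\]
Then $0\le h\le\min r_j$, and $h=0$ for collinear frequencies. The $w_j$ are signed group speeds, with $\partial w_j/\partial s_j=\iota_j\Lambda_j''$. Set
\[
\mu=K^{-5}\prod_{\sigma_j=i}r_j\ \text{ if the number of ion waves is odd},\qquad\mu=K^{-5}\ \text{ otherwise}.
\]

\begin{lemma}\label{res}
Suppose $|\Phi|\lesssim\mu$. After relabeling, $\pm\Phi=\Lambda_1-\Lambda_2-\Lambda_3$ with $\sigma_1\ne i$, and one of the following holds.
\begin{itemize}
\item[(A)] $\sigma_1=b$, $\sigma_2\ne i$, $\sigma_3=e$. Here $|w_1|\ge3/2$, and $|w_1|-|w_j|\ges1$ for $j=2,3$.
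\item[(B)] $\sigma_2\ne i$, $\sigma_3=i$. If $\sigma_1=\sigma_2$ we call the pair $\{1,2\}$ \emph{exceptional}.
\item[(C)] $\sigma_2=\sigma_3=i$. Here $r_2,r_3\ge4r_1$.
\end{itemize}
Moreover:

(i) Every nonexceptional pair satisfies $|w_j-w_k|+|\iota_j\Lambda_j''+\iota_k\Lambda_k''|\ges1$.

(ii) If $h\lesssim\mu$, some pair satisfies $|w_j-w_k|\ges\mu$. If there is an exceptional pair, it does so.

(iii) Let $r_*$ be a small constant. If two non-ion waves have $r_j\le r_*$, then we are in case (B), with $r_1\approx r_2\approx r_3^{1/2}$ and $|w_1-w_2|\gtrsim r_1$.
\end{lemma}

\begin{proof}
The signs cannot all agree. By Lemma \ref{disp} (ii),
\[
\Lambda_i(r_2)+\Lambda_i(r_3)-\Lambda_i(r_1)\ge r_2\big(p(r_2)-p(r_2+r_3)\big)\gtrsim K^{-4}r_1r_2r_3.
\]
Since $\Lambda_b\ge\Lambda_e\ge\Lambda_i+1/2$, this excludes $\sigma_1=i$. For $\sigma=e,b$, with $c_b=c$, the function $\Lambda_\sigma$ is $c_\sigma$-Lipschitz and $\Lambda_\sigma-c_\sigma r\gtrsim\la r\ra^{-1}$. Hence $\Lambda_\sigma(r_2)+\Lambda_\sigma(r_3)-\Lambda_\sigma(r_1)\gtrsim K^{-1}$, and only (A) is possible without ions. In (A) we have $\Lambda_b(r_1)\ge\Lambda_2(r_2)+0.9\ge1.9$, and the claims follow from $\Lambda_b'=c(1-\Lambda_b^{-2})^{1/2}$. In (C) we have $c_s(r_2+r_3)\ge0.9r_1$ and $|r_2-r_3|\le r_1$.

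(i) The pair $\{2,3\}$ in (A) has equal signs and convex dispersion relations. In (C) the longest side is an ion wave, so $w_2$ and $w_3$ have opposite signs. Next consider an ion wave and a non-ion wave whose speeds differ by less than $1/20$. The second derivative is at most $0.4$ in size for the first, and at least $0.9$ for the second. Finally, if a light wave and a Langmuir wave have speeds that close, then $\Lambda_b''=c^2(1-(\Lambda_b')^2/c^2)^{3/2}\ge2$, while $\Lambda_e''\le1.1$.

(ii) Only (B) remains. For an exceptional pair, convexity gives $|w_1-w_2|\ges|s_1+s_2|\ge r_3/2$. If $\sigma_1\ne\sigma_2$, then up to sign and $O(h)$, $\Phi$ is the phase of Lemma \ref{disp} (iii) with $(\sigma,\sigma')=(b,e)$ and collinear $\xi,\eta$. Its $\eta$-derivative is the difference of the signed speeds of the Langmuir and ion waves. If that were less than a small constant, we would have $|\xi-\eta|\approx1$. Since $\Lambda_b-\Lambda_e\approx\min(r,r^2)$, \eqref{Breg} would then give $|\Phi|\gtrsim1$.

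(iii) Case (A) is excluded because $r_2+r_3\ge r_1\gtrsim1$. In (B),
\[
\Lambda_i(r_3)=(\Lambda_1-\Lambda_2)(r_1)+O((r_*+K^{-5})r_3).
\]
So $(\sigma_1,\sigma_2)=(b,e)$ and $r_3\approx r_1^2$. Then $r_2=r_1+O(r_1^2)$, $|w_1|\ge3r_1$ and $|w_2|\le r_2$.
\end{proof}

\subsection{Linear dispersive estimates}

\begin{lemma}\label{lin}
Let $u=P_\lambda e^{-it\Lambda_\sigma}g$ and $t\approx T$.

(i) If $g$ is tame, then $\|u\|_{L^2L^\infty}\les\Lambda_\sigma(\lambda)^{1/2}\|g\|_X$.

(ii) Let $g$ be an $\ell$-atom with $\ell\le T^{1-\theta}$. Then $|u|\les\ell T^{-1}$ for $\sigma\ne i$, and $|u|\les\ell^{1/2}T^{-5/6}$ for $\sigma=i$. In all cases
\begin{equation}\label{L2Linf}
\|u\|_{L^2L^\infty}\les\min(1,\ell^{1/2}T^{-1/4}).
\end{equation}

(iii) In (ii) let $\sigma=i$ and $\lambda\ge T^{-2/3}$. For a small constant $c_*$ and $|x|\le c_*T$, we have $|u|+|\Omega u|+\lambda^{-1}|\nabla u|\les\lambda^{1/2}T^{-5/6}$.
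\end{lemma}

\begin{proof}
By (X1) we may take $g$ constant in time, with a single angular mode $m$. Stationary phase in the integral formula for the Bessel function gives
\begin{equation}\label{Bessel}
J_m(z)=\sum_\pm e^{\pm iz}j_m^\pm(z),\qquad|\partial^kj_m^\pm(z)|\lesssim\la m\ra^C\la z\ra^{-1/2-k}\quad(k\le3).
\end{equation}

(i) We have $|u|=C|\int e^{-it\Lambda(r)}J_m(r|x|)G(r)r\,dr|$, where $G$ is the radial part of $\widehat{P_\lambda g}$. Plancherel's theorem in $t$ and the bound $\lambda/\Lambda'(\lambda)\lesssim\Lambda(\lambda)$ give
\[
\int\big(|u|^2+\lambda^{-2}|\partial_{|x|}u|^2\big)dt\les\Lambda(\lambda)\la\lambda x\ra^{-1}\|g\|_{L^2}^2.
\]
Sobolev embedding in the variable $\lambda|x|$ now handles $|x|\le T$, with a logarithmic loss. For $|x|\ge T$ use $|u|\les(\lambda/T)^{1/2}\|g\|_{L^2}$.

(ii), (iii) For $\sigma\ne i$ the Hessian of $\Lambda_\sigma$ is $\ges1$, so stationary phase gives $|u|\les T^{-1}\|g'\|_{L^1}$. For $\sigma=i$, $u$ is the integral of the radial part of $g'$ against $s\,ds$, $s\le2\ell$, with kernel
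\[
\int e^{-it\Lambda_i(r)}J_m(r|x|)J_m(rs)\psi(r/\lambda)r\,dr,
\]
where $\psi$ is an annular cutoff. By van der Corput's lemma and Lemma \ref{disp} (ii), the kernel is $\les T^{-1/3}(|x|s)^{-1/2}$. This proves the ion bound for $|x|\ge c_*T$.

For $|x|\le c_*T$ the phase has derivative $\gtrsim T$. Then $k$ integrations by parts give $|u|\les\lambda^{3/2}(\lambda T)^{-k}\ell^{1/2}$. Take $k=1$ for (ii) and $k=2$ for (iii). The derivatives in (iii) only change $\psi$ and shift $m$. Finally, \eqref{L2Linf} follows by combining the pointwise bounds with (i).
\end{proof}

\section{Trilinear estimates}\label{S4}

The results of Section \ref{S3} and of this section hold for any $K\in[T^\delta,T^{2\gamma}]$, with $\les$ interpreted accordingly. For admissible $a_j$ and $\chi\in C_c^\infty(1/8,8)$, let
\[
\cT(g_1,g_2,g_3)=\iint\chi(t/T)\prod_{j=1}^3\big(a_j(D)e^{-i\iota_jt\Lambda_j}g_j\big)\,dx\,dt.
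\]

\begin{proposition}\label{tri}
Let $g_1$ be tame and $\|g_j\|_X\lesssim1$ for $j=1,2,3$. In (i)--(iii) assume that all frequencies are $O(K)$.

(i) $|\cT|\les1$.

(ii) If $g_1,g_2$ are atoms with scales $\ell_1\le\ell_2\le T^{1-\theta}$, then $|\cT|\les\ell_1^{1/2}T^{-1/4}$. For three ion waves, $|\cT|\les\ell_1^{1/2}T^{-1/3}$.

(iii) If $g_1$ is a $T^\beta$-atom, then $|\cT|\les T^{-\beta}$.

(iv) Let $\sigma_1\ne b$ and $\sigma_2=\sigma_3=b$. If $a_2,a_3$ are bounded and supported in $|\xi|\ge K$, then $|\cT|\les1$.
\end{proposition}

\subsection{Polar coordinates}
Parametrize $\xi_1+\xi_2+\xi_3=0$ by $r=(r_1,r_2,r_3)$, a common rotation and an orientation. The Jacobian is $r_1r_2r_3/(2\,\mathrm{area})$, and Heron's formula gives $\mathrm{area}\approx(r_1r_2r_3h)^{1/2}$. Cauchy--Schwarz in the rotation yields, for any $\kappa\ge0$,
\begin{equation}\label{polar}
\int_{\xi_1+\xi_2+\xi_3=0}\kappa(r)\prod_j|\hat g_j(\xi_j)|\lesssim\int\kappa(r)h^{-1/2}G_1(r_1)G_2(r_2)G_3(r_3)\,dr.
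\end{equation}
Here $r_j^{-1/2}G_j$ is the angular $L^\infty$ norm of $\hat g_j$ for $j=1$, and its angular $L^2$ norm for $j=2,3$. Thus $\|G_j\|_{L^2(dr)}\les\|g_j\|_{L^2}$. By \eqref{Bessel},
\begin{equation}\label{Ginf}
\|G_1\|_{L^\infty}\les\ell^{1/2}\qquad\text{if $g_1$ is an $\ell$-atom}.
\end{equation}
By \eqref{polar} at fixed time, the region $h\le T^{-20}$ is negligible.

For (i)--(iii) we restrict to a block $r_j\approx\lambda_j$, and evaluate $\mu$ at $(\lambda_1,\lambda_2,\lambda_3)$. Admissibility gives
\begin{equation}\label{amu}
|a_1a_2a_3|\les\mu^{1/2}.
\end{equation}
We split each $g_j$ that is not an atom at modulation $\mu$. If $\mu\le K/T$ we simply count all of $g_3$ as high modulation, since $\|g_3\|_{L^2L^2}\les\mu^{-1/2}$.

\subsection{High modulations}\label{highmod}
Let $\{j,k,l\}=\{1,2,3\}$, where $g_l$ has high modulation and $\lambda_k\le\lambda_j$. By (X1) we may assume that $g_j,g_k$ each have a single time frequency. After integration in $t$, \eqref{polar} and \eqref{amu} bound the contribution by
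\[
K^C\mu^{1/2}\int h^{-1/2}G_j(r_j)G_k(r_k)G_l(r_l,\Phi-\tau)\,dr,\qquad\|G_l\|_{L^2(\R^2)}\les\mu^{-1/2},
\]
for some $\tau$. We have $\int h^{-1}G_j^2G_k^2\,dr\les1$. Using $\Phi$ in place of $r_j$, and $\Lambda_j'\ges\lambda_j\ge\lambda_k$, we also have $\int G_l^2\,dr\les\mu^{-1}$. By Cauchy--Schwarz the contribution is $\les1$.

If $g_1$ is an atom, we use instead H\"older's inequality in $L^2L^\infty\times L^2L^2\times L^\infty L^2$. The contribution is then $\les\|P_{\lambda_1}e^{-i\iota_1t\Lambda_1}g_1\|_{L^2L^\infty}$, which Lemma \ref{lin} (ii) bounds as required in (ii).

\subsection{Low modulations}
By (X1) we may assume that each $g_j$ has a single time frequency. The time integral is $T\hat\chi(T(\Phi-\tau))$ with $|\tau|\le3\mu$. Up to a negligible error, its modulus is a superposition, of bounded total mass, of the measures $\delta(\Phi-\tau')$ with $|\tau'|\le4\mu$. Lemma \ref{res} applies on their supports. The region $h\approx H$ therefore contributes $\les\sup_{\tau'}\cT_H$, where
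\[
\cT_H=(\mu/H)^{1/2}\int G_1G_2G_3\,d\nu,\qquad d\nu=\delta(\Phi-\tau')1_{h\le2H}\,dr.
\]
Call the block \emph{singular} if two non-ion waves have $\lambda_j\le r_*/2$, and \emph{regular} otherwise. We claim that
\begin{equation}\label{TH}
\cT_H\les1,\qquad\cT_H\les\|G_1\|_{L^\infty}\cdot\begin{cases}H^{1/4}&\text{in a regular block,}\\H^{1/2}&\text{in a singular block.}\end{cases}
\end{equation}

We may split the support of $\nu$ into boundedly many pieces. On a given piece let $d_l$ be the supremum of the density of the $r_l$-marginal of $\nu$. All the maps below are semialgebraic, so they have bounded multiplicity where their Jacobians do not vanish. Cauchy--Schwarz gives
\begin{equation}\label{CS}
\int G_1G_2G_3\,d\nu\les d_l^{1/2}\ \text{ if }|w_l|\gtrsim1,\qquad\int G_1G_2G_3\,d\nu\les\|G_1\|_{L^\infty}(d_2d_3)^{1/2}.
\end{equation}
The map $(s_j,s_k)\mapsto(\Phi,h)$ has Jacobian $w_j-w_k$. Hence
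\begin{equation}\label{marg}
d_l\lesssim H/d\qquad\text{on the set where }|w_j-w_k|\ge d.
\end{equation}
In a singular block, Lemma \ref{res} (iii) and \eqref{marg} give $d_l\les H/\mu$ for the ion wave and $d_l\lesssim H$ for the other two. This proves \eqref{TH} there.

In a regular block at least two waves have speed $\gtrsim1$. Integrating out the $\delta$-function in one of them shows that $d_l\les1$ for every $l$. Moreover,
\begin{equation}\label{fold}
d_l\les H^{1/2}\qquad\text{if }\{j,k\}\text{ is not exceptional}.
\end{equation}
To see this we may assume $H\le K^{-C}$. Where $|w_j-w_k|\ge H^{1/2}$, use \eqref{marg}. Elsewhere both speeds are $\gtrsim1$. There the map $(s_j,s_k)\mapsto(\Phi,w_j-w_k)$ has Jacobian of size $|w_j||\iota_j\Lambda_j''+\iota_k\Lambda_k''|+O(H^{1/2})$, which is $\ges1$ by Lemma \ref{res} (i). This proves \eqref{fold}.

If $H\ge\mu$, then $d_l\les H/\mu$ for all $l$, and \eqref{TH} follows from \eqref{CS} and \eqref{fold}. Let $H\le\mu$. By Lemma \ref{res} (ii), at each point at least two of the three pairs satisfy $|w_j-w_k|\ges\mu$. For one of them the remaining wave has speed $\gtrsim1$, and the first bound in \eqref{TH} follows. For the second, choose $k$ with $|w_1-w_k|\ges\mu$, taking $\{1,k\}$ to be the exceptional pair if 1 belongs to it. Then $d_l\les H/\mu$ by \eqref{marg}, and $d_k\les H^{1/2}$ by \eqref{fold}. The claim is proved.

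\begin{proof}[Proof of Proposition \ref{tri} (i), (ii) and (iv)]
Summing \eqref{TH} in $H$ gives (i). For (iv) we use (X1) without splitting frequencies or modulations. Since $|w_1-w_2|\gtrsim1$ and $|w_3|\gtrsim1$ everywhere, \eqref{CS} and \eqref{marg} give $H^{-1/2}\int G_1G_2G_3\,d\nu\les1$ for every $\tau'$.

In (ii), three ion waves have no low-modulation contribution, by Lemma \ref{res}. Otherwise we may assume $\ell_1\le T^{1/2}$. Let $H_0=K^2/T$ in a regular block and $H_0=T^{-1/2}$ in a singular one. By \eqref{TH} and \eqref{Ginf}, the region $h\le2H_0$ is acceptable.

Cut off smoothly to $h\ge H_0$, by a product of cutoffs in the three quantities $r_1+r_2+r_3-2r_j$. Fix $t$, $\xi_3$ and one of $r_1,r_2$, and integrate by parts in the other. The angles of the triangle and the Jacobian are smooth at scale $h$, so a derivative of the amplitude in $r_j$ costs at most $\ell_j+K/H_0$. In a regular block choose $j\in\{1,2\}$ with speed $\gtrsim1$; each step gains $K^{-1}$. In a singular block, Lemma \ref{res} (iii) and $h\ge H_0$ force all speeds to be $\gtrsim T^{-1/4}$. There we choose $j=1$, and each step gains $KT^{-1/4}$. So this part is negligible.
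\end{proof}

\subsection{Noncollinear interactions}

\begin{proof}[Proof of Proposition \ref{tri} (iii)]
We now split at modulation $\min(\mu,T^{-1/8})$. As in Section \ref{highmod}, high modulations contribute $\les T^{1/16+\beta/2-1/4}$. Let $M=T^{8\beta}$. By \eqref{TH}, low modulations with $h\le2/M$ contribute $\les T^{-3\beta/2}$. It remains to treat a smooth cutoff to $h\ge1/M$, for a phase of type (A), (B) or (C) with the waves in any order.

Take $g_1$ with a single angular mode, and expand $g_2,g_3$ in angular modes. Integration over the common rotation pairs the mode $m$ of $g_2$ with one mode of $g_3$. By orthogonality it suffices to bound, uniformly in $m$, the operator on $L^2(\R_+)$ with kernel
\[
\int T\hat\chi(T(s-\tau))\,\mathfrak a(s,r_2,r_3)e^{\pm im\vartheta(s,r_2,r_3)}ds.
\]
Here $s=\Phi$ has replaced $r_1$, and $\vartheta$ is the angle between $\xi_2$ and $\xi_3$. The amplitude is supported in $r_j\lesssim M$. Both $\mathfrak a$ and $\vartheta$ have $C^4$ norm $\le M^C$ on an $M^{-C}$ neighborhood of that support.

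If $|m|\le T^{1/2}$, the kernel is $O(M^CT^{-1/2})$, because $\int\hat\chi=C\chi(0)=0$.

Let $|m|>T^{1/2}$ and fix $s=O(T^{-1/8})$. Put $\kappa=T^{-\sqrt\beta}$, and use a partition of unity on squares of side $\kappa M^{-C}$. Consider a square on which $|\partial_2\partial_3\vartheta|\ge\kappa$. One integration by parts bounds the kernel of the operator times its adjoint by $(M/\kappa)^C\la m(r_2-r_2')\ra^{-1}$. By Schur's test these squares contribute $(M/\kappa)^CT^{-1/8}$ in total. The other squares lie in the set $|\partial_2\partial_3\vartheta(0,\cdot)|\le3\kappa$. We show that it has measure $\lesssim M^C\kappa^{c_0}$, with $c_0>0$ independent of $\beta$. The Hilbert--Schmidt bound then finishes the proof, as $\beta$ is small.

The surface $\{r\in(0,\infty)^3:\Phi=0\}$ is a connected graph over $(r_2,r_3)$, since it is convex in the coordinates $\Lambda_j(r_j)$. On it define the analytic algebraic functions
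\[
z=\frac{r_1^2-r_2^2-r_3^2}{2r_2r_3},\qquad\Upsilon=(1-z^2)\partial_2\partial_3z+z\,\partial_2z\,\partial_3z.
\]
Where $r$ forms a triangle, $z=\cos\vartheta$ and $\Upsilon=-\sin^3\vartheta\,\partial_2\partial_3\vartheta$. Near a collinear point $1-z^2$ is a nonvanishing multiple of $h$, and along the surface $\partial h/\partial s_j=1-w_j/w_1$. So $\Upsilon\ne0$ at any collinear resonance with three distinct $w_j$.

Such a resonance exists. In the labeling of Lemma \ref{res}, choose $r$ so large that $\Lambda_1(r)>\Lambda_2(0)+\Lambda_3(r)$ and $\Lambda_1'(r)>\sup\Lambda_3'$. There is $r'>0$ with $\Lambda_1(r)=\Lambda_2(r')+\Lambda_3(r+r')$. The signed speeds $\Lambda_1'(r)$, $-\Lambda_2'(r')$ and $\Lambda_3'(r+r')$ are distinct.

Thus $\Upsilon\not\equiv0$, and $\sum_kp_k\Upsilon^k=0$ for some polynomials $p_k(r_2,r_3)$ with $p_0\not\equiv0$. Where $|\Upsilon|\le3\kappa$ we get $|p_0|\lesssim M^C\kappa$. The sublevel set estimate for a nonzero polynomial gives the required measure bound.
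\end{proof}

\section{Energy estimates}\label{S5}

We now assume \eqref{B1}--\eqref{B4} and $T/2<T^*$.

\subsection{Decomposing the profile}
Let $F=V_{\le T/4}$. We extend $V$ from $I_T$ to $[T/8,8T]$ by the formula
\[
V(t)=F+\int_0^{\min(t,\sup I_T)}(1-\varphi(4s/T))\partial_sV\,ds.
\]
By (X2) and the bootstrap assumptions,
\begin{equation}\label{ext}
\|\la x\ra^{\alpha_\rho}F_\rho\|_{L^2}+\|F\|_{H^N_\Gamma}+\|(T+|x|)^{\alpha-\theta}(V-F)\|_X+\sum_{k\le N}\|\mathcal J\Gamma^kV\|_X\lesssim\ep_1.
\end{equation}
Define
\[
\cA_k(t)=\sum_{j\le k}\Big(\|\Gamma^j(n,v,E,B)\|_{L^\infty}+\sup_\lambda\|P_\lambda\Pi\Gamma^jU\|_{L^\infty}\Big),\qquad\cA=\cA_{2N/3}.
\]

\begin{lemma}\label{dec}
Let $k\le2N/3$ and $\kappa=1-k/N$.

(i) For $L\le T^{1-5\theta}$ there are $\ell$-atoms $g_\ell$ and a tame $V'$ with
\[
\Pi\Gamma^kV=\ep_1\sum_{\ell\le L}\ell^{-\alpha\kappa}g_\ell+V',\qquad\|V'\|_X\lesssim\ep_1L^{-\alpha\kappa}.
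\]
For $\Pi V_\rho$ the same holds with coefficients $\ell^{-\alpha_\rho}$.

(ii) $\|\cA_k\|_{L^2(I_T)}\les\ep_1T^{-\kappa/9}$ and $\|\cA_k\|_{L^\infty(I_T)}\lesssim\ep_1T^{-\kappa/5}$.

(iii) If $g_1$ is a component of $\Pi\Gamma^kV^\pm$ and $g_2,g_3$ have frequencies $O(K_1^2)$, then
\[
|\cT(g_1,g_2,g_3)|\lesssim\ep_1T^{-\beta/20}\|g_2\|_X\|g_3\|_X.
\]
\end{lemma}

\begin{proof}
For (i), write $V=\sum_{\ell\le L}Q_\ell F+(V-Q_{\le L}F)$ and interpolate in \eqref{ext} between zero and $N$ vector fields. For (ii), the contribution of $1-\Pi$ is negligible by \eqref{B1}. Apply Lemma \ref{lin} with $L=T^{1/2}$ for the first bound. For the second take $L=T^{1-5\theta}$, and use Bernstein's inequality for $V'$. For (iii) take $L=T^\beta$, and use Proposition \ref{tri} (i) and (iii) with $K_1^2$ in place of $K$.
\end{proof}

Part (ii) contains the decay asserted in Proposition \ref{boot}.

\subsection{High-low operators}
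Let $u$ be a component of $P_\lambda\Pi\Gamma^{k_1}U_{\sigma'}^\pm$ with $k_1\le N/2$, and let $\omega=\Lambda_{\sigma'}(\lambda)$. On $I_T$,
\begin{equation}\label{ubd}
\begin{gathered}
\|\omega^{-1/2}u\|_{L^2L^\infty}\les\ep_1,\qquad\|\omega^{-1/2}u\|_{L^\infty L^\infty}\les\ep_1T^{-1/30},\\
\|\omega^{-1/2}(\partial_t\pm i\Lambda_{\sigma'})u\|_{L^\infty}\les\cA^2.
\end{gathered}
\end{equation}
The first bound is Lemma \ref{lin} (i). The second follows from $|u|\lesssim\ep_1\min(\lambda,T^{-1/15})$. The third holds because $a_0$ in \eqref{term} is admissible.

Let $\Op(\mathfrak m;u)W$ be the bilinear multiplier with symbol $\mathfrak m(\eta,\zeta)$, where $\eta$ is the frequency of $u$ and $\zeta$ that of $W$. We write $\mathfrak m\in S^s$ if $\mathfrak m$ is supported in $|\eta|\approx\lambda$, $|\zeta|\ge K_1/2$, and
\[
|\nabla_\eta^j\nabla_\zeta^k\mathfrak m|\les\lambda^{-j}|\zeta|^{s-k}\qquad(j,k\le100).
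\]
Expanding in a Fourier series in $\eta$ gives
\begin{equation}\label{sep}
\Op(\mathfrak m;u)=\sum_{z\in\Z^2}\la z\ra^{-10}u_z\,a_z(D),\qquad u_z(x)=u(x+c'z/\lambda),
\end{equation}
where the $a_z$ are symbols of order $s$ with seminorms $\les1$. So the only calculus we need is the standard fact that commuting a multiplier with a smooth function lowers its order by one.

Suppose $\Op(\mathfrak m;u)$ acts on $W_{\sigma''}^\pm$ and its output belongs to the branch $\sigma$. The phase is
\[
\Phi=\Lambda_\sigma(\zeta+\eta)\mp\Lambda_{\sigma''}(\zeta)\mp\Lambda_{\sigma'}(\eta),
\]
with independent signs. We call the term \emph{diagonal} if its input is $W_\sigma^+$. The speeds $c_i,1,c$ are distinct, so $|\Phi|\gtrsim|\zeta|$ for every other term.

For $W=\Gamma^kU$ with $k\le N$ we have
\begin{equation}\label{Wt}
(\partial_t+i\Lambda)W=2\cQ(U,W)+S,\qquad S=\sum_{\substack{k_1+k_2=k\\1\le k_1\le k_2}}C\cQ(\Gamma^{k_1}U,\Gamma^{k_2}U).
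\end{equation}
(For $k=0$ take $S=-\cQ(U,U)$; it is treated like the other terms of $S$.) Here $\|S\|_{L^2}+\|\cQ(U,W)\|_{H^{-1}}\lesssim\ep_1\cA$. The terms of $S$ with $k_1>N_0$ are bounded in $H^{N_0-1}$, hence negligible at frequencies $\gtrsim K_1$.

\subsection{Bounding the time derivative of the profile}

\begin{proposition}\label{dtV}
The left side of \eqref{B2} is $\lesssim\ep_1^2T^{-\delta}$. Consequently $\|U_b\|_{H^N_\Gamma}\lesssim\ep+\ep_1^2$.
\end{proposition}

\begin{proof}
In the high-frequency factor, $\cQ_e$ and $\cQ_i$ have order 1 and $\cQ_b$ has order 0. This settles bounded $T$. It also lets us apply $\Pi$ to the factor with fewer vector fields, with a negligible error.

For the outputs $e,i$, frequencies above $K_1^2$ are negligible because of $\mathcal J$. At lower frequencies, the symbol of $\mathcal J$ at the output is bounded by a multiple of its symbol at the second input. So Lemma \ref{dec} (iii), \eqref{ext} and (X3) give the bound. The same argument handles the output $b$ at frequencies $\lesssim K_1$.

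It remains to treat $P_{>K_1}\cQ_b$. If the high-frequency input is a light wave, then the low-frequency factor is a density, which contains no light wave. The term has order $-1$, so Proposition \ref{tri} (iv) bounds it by $K^CK_1^{-1}\ep_1^2$.

The other terms are not diagonal. They have the form $G=\omega^{1/2}e^{it\Lambda_b}\Op(\mathfrak m;u)W^\pm_{\sigma''}$ with $\mathfrak m\in S^0$. Let $G'$ be the same expression with the symbol $\mathfrak m/(i\Phi)\in S^{-1}$. By \eqref{ubd}, \eqref{Wt} and Lemma \ref{dec} (ii),
\[
\|G\|_{L^2L^2}+\|G'\|_{L^2L^2\cap L^\infty L^2}+\|G-\partial_tG'\|_{L^1L^2}\les\ep_1^2T^{-1/27}.
\]
The same bound follows for $\|1_{I_T}G\|_Y$: use the first term for $|\tau|\ge1$, and integrate by parts in time for $|\tau|\le1$. The bound on $U_b$ follows from (X2) by summing in $T$.
\end{proof}

\subsection{Defining the energy}
Let $\sigma\in\{e,i\}$ and $P=P_{>1}$. By \eqref{Q}, and since $\mathbf O-I$ has order $-2$,
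\[
2\cQ_\sigma(U,W)=-v_\sigma\cdot\nabla W_\sigma+n_\sigma P\Lambda_\sigma\Im W_\sigma+O_{L^2}(\cA_{10}\|W\|_{L^2}).
\]
We symmetrize with the unknown
\[
\cW_\sigma=W_\sigma+P\big[((1+n_\sigma)^{-1/4}-1)P\Re W_\sigma+i((1+n_\sigma)^{1/4}-1)P\Im W_\sigma\big].
\]
Then $\|\cW_\sigma-W_\sigma\|_{L^2}\lesssim\ep_1\cA_0$, and
\begin{equation}\label{good}
(\partial_t+i\Lambda_\sigma+\mathcal B_\sigma)\cW_\sigma=S_\sigma+O_{L^2}(\ep_1\cA_{10}),\qquad\mathcal B_\sigma=v_\sigma\cdot\nabla+i(\sqrt{1+n_\sigma}-1)P\Lambda_\sigma.
\end{equation}
The operator $\mathcal B_\sigma+\mathcal B_\sigma^*$ has norm $O(\cA_{10})$ on $L^2$. So, apart from the terms containing $S$, the derivative of $\|\cW\|_{L^2}^2$ is a bounded quadratic form in $W$. This form depends smoothly on $(n,v)\in W^{10,\infty}$ and vanishes at $(n,v)=0$. Extracting its linear part gives
\begin{equation}\label{dE}
\frac d{dt}\sum_\sigma\|\cW_\sigma\|_{L^2}^2=\mathcal C+2\Re\sum_\sigma\la S_\sigma,W_\sigma\ra+O(\ep_1^2\cA^2),
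\end{equation}
where
\[
\mathcal C=\Re\sum_\sigma\Big[4\la\cQ_\sigma(U,W),W_\sigma\ra+\int\tfrac12(\nabla\cdot v_\sigma)(PW_\sigma)^2+in_\sigma PW_\sigma\,\Lambda_\sigma PW_\sigma\Big].
\]

The form $\mathcal C$ has two properties. First, it has order zero in $W$. Indeed the transport term is skew to leading order, and the remaining terms of order one combine into $\int\Re W_\sigma\,[n_\sigma,P\Lambda_\sigma]\Im W_\sigma$.

Second, \emph{it has no diagonal term}. Indeed $2i\cQ(U,\cdot)$ is the Hessian of $H_3$, hence symmetric for the real inner product. Therefore $\Re\la\cQ(U,W),W\ra$ changes sign under $W\mapsto iW$. Taking $W$ with only a $\sigma$-component, we see that no term $W_\sigma\overline{W_\sigma}$ occurs.

\subsection{Local smoothing}

\begin{lemma}\label{smooth}
For $W=\Gamma^kU$ and $k\le N$, we have $\|\la x\ra^{-2/3}P_{>K_1/8}W_e\|_{L^2(I_T)L^2}\les\ep_1T^{7/36}$.
\end{lemma}

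\begin{proof}
By Lemma \ref{dec} (ii) we may replace $W_e$ by $\cW_e$. After a conical partition of unity it suffices to treat $Z=a(D)\cW_e$, where $a$ has order zero and is supported in $\xi_1\ge|\xi|/2\ge K_1/16$. Let $\varrho=\la x_1\ra^{-2/3}$, and let $\phi(x_1)$ be a bounded primitive of $\varrho^2$. By \eqref{good},
\[
\frac d{dt}\la\phi Z,Z\ra=\la i[\Lambda_e,\phi]Z,Z\ra+O\big(\ep_1^2(\cA_{N_0+10}+T^{-5})\big).
\]
All derivatives of $\varrho$ are $O(\varrho)$, so $i[\Lambda_e,\phi]=\varrho\,((\partial_1\Lambda_e)(D)+R)\,\varrho$ with $R$ of order $-1$. Up to a negligible error, $\varrho Z$ has frequencies in $\xi_1\ge|\xi|/3\gtrsim K_1$. Hence the commutator term is at least $\frac14\|\varrho Z\|_{L^2}^2$, up to a negligible error. Integrate in time, and use $\|\cA_{N_0+10}\|_{L^1(I_T)}\les T^{1/2-1/9}=T^{7/18}$.
\end{proof}

\subsection{Bounding the cubic terms}

\begin{proposition}\label{energy}
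$\|U(t)\|_{H^N_\Gamma}\lesssim\ep+\ep_1^{3/2}$ on $[0,T^*]$.
\end{proposition}

\begin{proof}
By Proposition \ref{dtV}, it suffices to show that the integral of \eqref{dE} over any interval $J\subset I_T$ is $\lesssim\ep_1^3T^{-\delta}$. This is clear for bounded $T$. For the last term of \eqref{dE} it follows from Lemma \ref{dec} (ii).

In the cubic terms we apply $\Pi$ to the factor $U$ or $\Gamma^{k_1}U$, with a negligible error. We then split the second factor at frequency $K_1$. The low part is $\lesssim K_1^C\ep_1^3T^{-\beta/20}$, by Lemma \ref{dec} (iii), \eqref{ext}, (X2) and (X3). In the high part we may assume $k_1\le N_0$. It is a sum of terms
\[
\omega^{1/2}\int_J\la\Op(\mathfrak m;u)(W'_{\sigma''})^\pm,W_\sigma\ra dt,\qquad\mathfrak m\in S^0,
\]
where $W'=W$ for $\mathcal C$, and $W'=\partial_j\Gamma^{k_2}U$ for $S$. In both cases $W'$ carries at most $N$ vector fields.

\textbf{Case 1:} The term is not diagonal. Then $\mathfrak m/\Phi\in S^{-1}$, which makes up for the derivative lost in \eqref{Wt}. Integration by parts in time gives the bound $K^C\ep_1^3T^{-1/30}$.

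Diagonal terms come only from $S$. Their phase is
\[
\Phi=\eta\cdot\int_0^1\nabla\Lambda_\sigma(\zeta+s\eta)\,ds\mp\Lambda_{\sigma'}(\eta).
\]
We have $|\Phi|\ges\omega$ in each of the following situations:
\begin{itemize}
\item $\sigma'\ne i$, because $|\nabla\Lambda_\sigma|\le1$ and $\Lambda_{\sigma'}(\eta)-|\eta|\gtrsim K^{-1}$;
\item $\sigma'=\sigma=i$, because $|\Phi|\ge|\eta|\,(p(|\eta|)-p(K_1/4))$;
\item $\sigma'=i$, $\sigma=e$ and $|\eta\cdot\zeta|\ge|\eta||\zeta|/2$, because $c_s\le1/10$.
\end{itemize}
After a smooth angular partition, two cases remain.

\textbf{Case 2:} The term is diagonal and $|\Phi|\ges\omega$. We replace $W,W'$ by their symmetrized versions $\cW,\cW'$, with an error $\les\ep_1^2\|\cA\|_{L^2}^2$. Now $\omega\mathfrak m/\Phi\in S^0$. Put $\mathcal O=\Op(\omega\mathfrak m/\Phi;\omega^{-1/2}u)$. Then the integrand is a constant multiple of the cubic part of $\frac d{dt}\la\mathcal O\cW'_\sigma,\cW_\sigma\ra$. By \eqref{good}, the only other terms of order one in this derivative are
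\[
-\la\mathcal O\mathcal B_\sigma\cW'_\sigma,\cW_\sigma\ra-\la\mathcal O\cW'_\sigma,\mathcal B_\sigma\cW_\sigma\ra=\big\la\big([\mathcal B_\sigma,\mathcal O]-(\mathcal B_\sigma+\mathcal B_\sigma^*)\mathcal O\big)\cW'_\sigma,\cW_\sigma\big\ra.
\]
By \eqref{sep}, the operator on the right has norm $\les\cA\|\omega^{-1/2}u\|_{L^\infty}$. So all the quartic terms are $\les\ep_1^2(\cA^2+\cA\|\omega^{-1/2}u\|_{L^\infty})$. By \eqref{ubd}, these and the boundary terms contribute $\les\ep_1^3T^{-1/30}$.

\textbf{Case 3:} $\sigma'=i$, $\sigma=e$ and $|\eta\wedge\zeta|\gtrsim|\eta||\zeta|$. Here $\omega\approx\lambda$. If $\lambda\le T^{-2/3}$, then $\|\omega^{1/2}u\|_{L^1L^\infty}\les\ep_1\lambda T^{1/2}\le\ep_1T^{-1/6}$ by \eqref{ubd}, which suffices.

Otherwise write $\mathfrak m\zeta_j=\lambda^{-1}(\eta\wedge\zeta)\mathfrak m'$ with $\mathfrak m'\in S^0$. By \eqref{sep}, the term is a bounded multiple of
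\[
\lambda^{-1/2}\sum_z\la z\ra^{-10}\int_J\big\la\nabla u_z\wedge\nabla a_z(D)\Gamma^{k_2}U_e,\ P_{>K_1/8}W_e\big\ra dt.
\]
In polar coordinates one sees that $|\nabla f\wedge\nabla g|\lesssim\la x\ra^{-1}|\Gamma^1f||\Gamma^1g|$. Since $k_2<N$, we have $\|\Gamma^1a_z(D)\Gamma^{k_2}U\|_{L^2}\les\ep_1$. We claim that
\begin{equation}\label{locdec}
\lambda^{-1/2}\|\la x\ra^{-1/3}\Gamma^1u_z\|_{L^2L^\infty}\les\la z\ra^2\ep_1T^{-\alpha+2\theta}.
\end{equation}
Indeed, $|\Gamma^1u_z|$ is $\les$ a translate of $|\Omega u|+\la z\ra\lambda^{-1}|\nabla u|$. If $|z|\ge T^{1/4}$, the claim follows from \eqref{ubd}. If not, the translation is $o(T)$, and we apply Lemma \ref{dec} (i) with $L=T^{1-5\theta}$. Lemma \ref{lin} (i) handles $V'$. It also handles the atoms in $|x|\ge c_*T/2$, where the weight gains $T^{-1/3}$. In $|x|\le c_*T/2$, Lemma \ref{lin} (iii) gives the same gain.

By \eqref{locdec} and Lemma \ref{smooth}, the term is $\les\ep_1^3T^{7/36-2/9+2\theta}=\ep_1^3T^{-1/36+2\theta}$.
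\end{proof}

\section{$Z$-norm estimates}\label{S6}

It remains to improve \eqref{B3} and \eqref{B4}. Each $\partial_tV_\rho$ is a finite sum of terms
\[
\mathcal N=e^{it\Lambda_\sigma}a_0(D)\big[a_1(D)U_{\rho_1}^\pm\cdot a_2(D)U_{\rho_2}^\pm\big],
\]
where $\sigma$ is the branch of $\rho$. If $\rho_j=b_+$, we take $a_j$ supported where the speed is at least $1/4$. If $\rho=b_-$, then $a_0$ is supported where the speed is at most 1.

If $\sigma\ne i$, then by \eqref{Q} we can write $a_0$ as a sum of symbols that are smooth at the origin, each possibly multiplied by a Riesz transform. Riesz transforms are bounded for the $A_2$ weights in \eqref{B3} and \eqref{B4}, uniformly in $T$. We may therefore assume that $a_0$ is smooth when $\sigma\ne i$.

The Sobolev inequality $\|\la x\ra^{1/2}g\|_{L^\infty}\lesssim\|g\|_{H^2_\Gamma}$ and the boundedness of $\nabla\Lambda$ give the rough bound
\begin{equation}\label{crude}
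\|\la x\ra^{1/2}\mathcal N(t)\|_{L^2}\lesssim\ep_1^2\la t\ra^{1/2}.
\end{equation}
With \eqref{U0}, this settles bounded $T$. It also settles the region $|x|\ge T^{10}$.

\subsection{Bounding the increments}
Let $\chi(s)=\varphi(s)-\varphi(2s)$ for $s>0$, so that $V_T=\int\chi(t/T)\partial_tV\,dt$.

\begin{proposition}\label{incr}
We have $\|1_{I_T}\mathcal N\|_Y\les\ep_1^2T^{-\alpha}$. If $2T\le T^*$, then
\begin{equation}\label{inc2}
\Big\|\int\chi(t/T)\mathcal N\,dt\Big\|_{L^2}\les\ep_1^2T^{-\alpha_\rho-\gamma/4}.
\end{equation}
\end{proposition}

\begin{proof}
Apply $\Pi$ to both inputs, with a negligible error. Decompose them by Lemma \ref{dec} (i) with $L=T^{1-5\theta}$. By Lemma \ref{dec} (iii) and Proposition \ref{tri} (i), the terms containing $V'$ have $Y$ norm $\les\ep_1^2T^{-\alpha+2\theta-\beta/20}$. This suffices for both claims.

Consider two atoms with scales $\ell_j=T^{y_j}$, $y_1\le y_2$. By Proposition \ref{tri} (i) and (ii), their contribution to the $Y$ norm is
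\begin{equation}\label{atoms}
\les\ep_1^2\min(1,\ell_1^{1/2}T^{-1/4})\,\ell_1^{-\alpha_{\rho_1}}\ell_2^{-\alpha_{\rho_2}}
\le\ep_1^2\,T^{-\alpha-\frac1{18}\max_j|y_j-\frac12|}\prod_{j=1,2}\ell_j^{-\gamma\rk(\rho_j)}.
\end{equation}
Here we used $\frac12-2\alpha=\frac1{18}\le\alpha$. This proves the first claim. It also proves \eqref{inc2}, unless
\begin{equation}\label{crit}
|y_j-\tfrac12|\le200\gamma\quad(j=1,2)\qquad\text{and}\qquad\rk(\rho_1)+\rk(\rho_2)\le2\rk(\rho).
\end{equation}

Assume \eqref{crit}. If $\rho=i$, all three waves are ion waves, and Proposition \ref{tri} (ii) gains a further $T^{-1/13}$. So let $\rho\ne i$.

We first remove low input frequencies. Bernstein's inequality and admissibility give
\begin{equation}\label{lowi}
\|P_{\le\lambda}\partial_tV_i\|_{L^2}\lesssim\ep_1^2\lambda^{3/2}\qquad(\lambda\le1).
\end{equation}
Together with \eqref{U0} and \eqref{B4}, this implies
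\[
\|P_{\le\lambda}F_i\|_{L^2}\lesssim\ep\lambda^{1/4}+\ep_1\sum_{T'}\min(T'\lambda^{3/2},T'^{-\alpha})\lesssim\ep_1\lambda^{1/4}.
\]
For $\lambda=T^{-0.48}$ we have $\lambda\ell_j\ge T^{0.01}$. Hence $\|P_{\le\lambda}Q_{\ell_j}F_i\|_{L^2}\lesssim\ep_1T^{-0.12}$, which improves on $\ep_1\ell_j^{-\alpha}$ by at least $T^{-1/200}$. For the other branches use $\|P_{\le\lambda}g\|_{L^2}\lesssim\lambda\ell$, valid for any $\ell$-atom. By Proposition \ref{tri} (i), we may thus assume that ion inputs have frequency $\ge T^{-0.48}$ and the other inputs frequency $\ge T^{-0.6}$.

We show that what remains is negligible. Its Fourier transform is
\[
\iint\chi(t/T)e^{it\Phi(\xi,\eta)}\mathfrak a(\xi,\eta)\,d\eta\,dt,\qquad\Phi=\Lambda_\sigma(\xi)\mp\Lambda_{\sigma_1}(\xi-\eta)\mp\Lambda_{\sigma_2}(\eta).
\]
Each $\eta$-derivative of $\mathfrak a$ or of $\nabla_\eta\Phi$ costs at most $T^{0.6}$. So regions where $|\Phi|\ges1$ or $|\nabla_\eta\Phi|\ges1$ are negligible, by integration by parts in $t$ or $\eta$.

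\textbf{Case 1:} Neither input is an ion wave. Where $|\Phi|\lesssim K^{-5}$, we are in case (A) of Lemma \ref{res}. If the output were wave 1 of that lemma, then $\rho=b_+$ and the ranks of the inputs would add up to at least 3, contrary to \eqref{crit}. So wave 1 is an input. Then the speeds of the inputs differ by $\ges1$, and $|\nabla_\eta\Phi|\ges1$.

\textbf{Case 2:} Both inputs are ion waves. Where $|\Phi|\lesssim K^{-5}$, we are in case (C). The inputs have the same sign, and $\eta$ and $\xi-\eta$ form an obtuse angle. So $|\nabla_\eta\Phi|\gtrsim1$.

\textbf{Case 3:} Exactly one input is an ion wave, say the one at frequency $\eta$. If the other input is conjugated, then $|\Phi|\gtrsim1$. If its speed lies outside $[c_*,1/8]$, then $|\nabla_\eta\Phi|\gtrsim1$. We may therefore cut off to speeds in $[c_*/2,1/6]$, which excludes $\rho_1=b_+$. The combination $\rho_1=b_-$, $\rho=e$ is excluded by \eqref{crit}. Hence $\Lambda_\sigma\ge\Lambda_{\sigma_1}$, and \eqref{Breg} gives
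\[
\mathcal L(t\Phi)\ges T|\eta|^2,\qquad\mathcal L=t\partial_t-\eta\cdot\nabla_\eta.
\]
The higher $\mathcal L$-derivatives of $t\Phi$ are $\les\mathcal L(t\Phi)$, since $\eta\cdot\nabla_\eta(\Phi-\eta\cdot\nabla_\eta\Phi)=-|\eta|^2\partial_{|\eta|}^2\Phi$. As $|\xi-\eta|\approx1$, each application of $\mathcal L$ to the amplitude costs $\les|\eta|\max_j\ell_j$. So every integration by parts with $\mathcal L$ gains $K^C\max_j\ell_j/(T|\eta|)\le T^{-0.01}$.
\end{proof}

\subsection{Bounding the exterior region}

\begin{proof}[Proof of Proposition \ref{boot}]
Propositions \ref{dtV} and \ref{energy} improve \eqref{B1} and \eqref{B2}, and Lemma \ref{dec} (ii) gives the decay. In the region $|x|\lesssim T^{1+\gamma/2}$, Proposition \ref{incr} improves \eqref{B3} and \eqref{B4}, because $\alpha_\rho<1/4$. In view of \eqref{crude} and (X2), it remains to show that
\begin{equation}\label{far}
\|1_{I_T}Q_L\mathcal N\|_Y\les\ep_1^2L^{-2\alpha+2\theta}\qquad\text{for }T^{1+\gamma/2}\le L\le T^{10}.
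\end{equation}

Apply $\Pi$ to both inputs. If $\sigma=i$, the argument for \eqref{lowi} shows that output frequencies $\lesssim K/L$ contribute $\les\ep_1^2TL^{-3/2}$. We remove them. Write each input profile as $g'+g''$, where $g'=P_{>K/L}\Pi Q_{\le L/K}V_{\rho_j}$. By \eqref{ext} and the inequality $\|P_{\le\lambda}g\|_{L^2}\lesssim\lambda^s\|\la x\ra^sg\|_{L^2}$ for $0\le s<1$, we have $\|g''\|_X\les\ep_1L^{-\alpha+\theta}$. So the interaction of the two parts $g''$ satisfies \eqref{far}, by Proposition \ref{tri} (i).

Group velocities are bounded and $T\le L/K$. By nonstationary phase, the kernel of $a(D)P_{\le CK}P_{>K/L}e^{\pm it\Lambda}$ is $O(T^{-100})$ in $L^1(|x|\ge L/20)$, for every admissible $a$. The factor $P_{>K/L}$ is not needed when $a$ and $\Lambda$ are smooth at the origin. Hence a product containing a factor $g'$ is negligible outside $|x|\le L/10$. After the output multiplier is applied, it is negligible on the support of $Q_L$. This proves \eqref{far}, and with it Proposition \ref{boot} and Theorem \ref{main}.
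\end{proof}

\end{document}
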